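# Critical eigenclasses and $p$-adic $L$-functions for classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bellaïche determined the Hecke eigenspace of a decent refined modular form, critical or not, in distribution-valued modular symbols. We extend the cuspidal case of his theorem to unitary, symplectic and odd orthogonal groups of any rank. It holds at every regular refinement with irreducible Galois representation. We need no vanishing of Selmer groups, no Taylor–Wiles hypothesis and no smoothness of the eigenvariety. For groups other than $\mathrm{GL}_2$ that are not compact at infinity, we assume that the localized cohomology lies in one degree.

## 1. Introduction

### 1.1. Objectives and earlier work

In Stevens' approach, a $p$-adic $L$-function is obtained by evaluating a Hecke eigenclass in cohomology with coefficients in distributions. At a critical refinement one must first find this class. Bellaïche [Be, Theorem 1] proved that for a decent refined newform the eigenspace is a line for each sign. For a cusp form, this line specializes to zero exactly when the refinement is critical. In his proof, the vanishing of an adjoint Selmer group makes the eigencurve smooth, and smoothness makes the module of symbols free.

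Newton and Thorne [NT] have since proved the vanishing needed for cusp forms. Bergdall and Hansen [BH] carried the method over to Hilbert modular forms. Betina and Williams [BW] treated a double root of the Hecke polynomial.

In higher rank both steps of the method fail. Breuil, Hellmann and Schraen [BHS] showed that unitary eigenvarieties are singular at sufficiently critical points. Hellmann, Hernandez and Schraen [HHS] showed that the sheaf of overconvergent forms need not be free there.

The closest earlier result that I know is also in [HHS]. For definite unitary groups in three variables, under Taylor–Wiles hypotheses, they identify the patching functor on category $\mathcal O$ with a sum of copies of a functor of Bezrukavnikov [Bez]. Their statement on dual Verma modules is the counterpart of Bellaïche's theorem. They expect the identification in every rank.

Here we prove the eigenspace theorem in every rank, for three families of groups, and without patching.

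### 1.2. Notations and conventions

Let $p$ be a prime and $F$ a totally real field. The group $G$ is one of the following:

- $\mathrm{GL}_2$, with $F=\mathbb Q$;
- a unitary group attached to a CM extension $F'/F$;
- a form of $\mathrm{Sp}_{2g}$ or $\mathrm{SO}_{2g+1}$ over $F$.

Outside the unitary case put $F'=F$. We assume that $G$ is split at every $v\mid p$. A split place of a unitary group is identified with a chosen place of $F'$ above it. The dual group is $\mathrm{GL}_n$, $\mathrm{SO}_n$ with $n=2g+1$, or $\mathrm{Sp}_n$ with $n=2g$. Its standard representation has weights $e_1>\dots>e_n$.

Fix a large finite extension $L/\mathbb Q_p$, with integers $\mathcal O_L$, and an isomorphism $\bar L\simeq\mathbb C$. Let $B\supset T$ be a Borel subgroup and a maximal torus of $G_p=\prod_{v\mid p}G(F_v)$. Let $\mathfrak g\supset\mathfrak t$ be the Lie algebras of $G_p$ and $T$, tensored over $\mathbb Q_p$ with $L$. They have one factor for each embedding $\tau:F\to L$.

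Let $\hat G$ be the product over $\tau$ of copies of the dual group. Its Cartan algebra is $\mathfrak t^*$, and its Weyl group is $W$, with longest element $w_0$. **A root always means a root of $\hat G$**, so it is a linear form on $\mathfrak t^*$. We write $\varrho\in\mathfrak t^*$ for the half-sum of the positive coroots.

Let $I$ be the Iwahori subgroup attached to the opposite Borel, and put $T^+=\{a\in T: aIB\subset IB\}$. For a character $\kappa$ of $T$, let $\mathcal D_\kappa$ be the dual of the space of locally analytic functions on $IB$ satisfying $f(gb)=\kappa(b)f(g)$. If $\lambda$ is dominant and algebraic, $\mathcal D_\lambda$ maps onto the algebraic representation $V_\lambda$.

Fix a tame level $K^p$, hyperspecial outside a finite set $\Sigma$ containing the places above $p$. Let $Y$ be the locally symmetric space of level $K^pI$. Let $\mathbf H$ be the $L$-algebra generated by the operators $U_a=[IaI]$, $a\in T^+$, and by the spherical Hecke algebras at the split places outside $\Sigma$. For a system of eigenvalues $x:\mathbf H\to L$, we denote the eigenspace by $[x]$ and the generalized eigenspace by a subscript $(x)$.

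### 1.3. Reminder on Galois representations and refinements

Let $\pi$ be a discrete automorphic representation, cuspidal if $G=\mathrm{GL}_2$. Assume that it is unramified outside $\Sigma$ and has cohomology with coefficients in $V_\lambda$. Suppose that at a split place $v$ the operators $U_a$ act on an Iwahori-fixed vector by $\chi(a)^{-1}$, for an unramified character $\chi$. Put
$$\varphi_{v,i}=\chi(e_i(\varpi_v))\,q_v^{\,i-1}\qquad(1\le i\le n).$$
Changing the vector only changes the order of these numbers. The cyclotomic character $\varepsilon$ has Sen weight $1$.

**(G)** For every such $\pi$ there is a semisimple representation $\rho_\pi:\mathrm{Gal}_{F'}\to \mathrm{GL}_n(\bar L)$, unramified outside $\Sigma$, with the following properties.

- At split places $v\notin\Sigma$, geometric Frobenius has eigenvalues $\varphi_{v,i}$.
- At $v\mid p$ it is de Rham, with $\tau$-Sen weights $e_i(\lambda_\tau)+1-i$. If $\pi_v$ has Iwahori-fixed vectors, it is semistable and its linearized Frobenius has eigenvalues $\varphi_{v,i}$.
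- In the symplectic and orthogonal cases, an irreducible $\rho_\pi$ has a perfect pairing with values in $\varepsilon^{1-n}$. It is symmetric for odd $n$ and alternating for even $n$.

Statement (G) is a theorem for $\mathrm{GL}_2$ and for definite unitary groups [La, Sh, CH, Ca]. For symplectic and orthogonal groups that are quasi-split at all finite places, it follows from Arthur's classification [Ar, Ta] together with [CH, Ca, BC2].

A *refined system of weight $\lambda$* is a system $x$ occurring both in $\pi_f^{K^pI}$, for some such $\pi$, and in $H^*_c(Y,V_\lambda)$. We put $\rho_x=\rho_\pi$. We call $x$ *regular* if, for each $v\mid p$, the $\varphi_{v,i}$ are distinct. This is the assumption $\alpha\ne\beta$ of [Be].

For regular $x$, the ordered Frobenius eigenlines define a flag in each $D_{\rm dR}(\rho_x)_\tau$. We call $x$ *critical* if, for some $\tau$, this flag is not in general position with the Hodge flag.

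Let $\bar{\mathfrak m}$ be the maximal ideal of the integral tame Hecke algebra defined by the reduction of $x$.

**(V)** Either $G=\mathrm{GL}_2$ and $d=1$, or there is an integer $d$ with the following property. At level $K^pI'$, for all small open normal subgroups $I'\subset I$, consider cohomology with coefficients in the residue field of $L$, localized at $\bar{\mathfrak m}$. Then $H^i_c\to H^i$ is bijective for all $i$, and both groups vanish for $i\neq d$.

If $G$ is compact at infinity, (V) holds trivially with $d=0$. For Shimura varieties it is the subject of the vanishing theorems [CS, YZ], when $\bar{\mathfrak m}$ is generic and does not occur in the boundary. We write $H(\cdot)=H^d_c(Y,\cdot)$, and $\mathrm{sp}:H(\mathcal D_\lambda)\to H(V_\lambda)$ for the specialization map.

### 1.4. Results

#### 1.4.1. Eigenspaces

**Theorem 1.** *Assume (G) and (V). Let $x$ be a regular refined system of weight $\lambda$ with $\rho_x$ absolutely irreducible, and put $m=\dim H(V_\lambda)[x]$. Then*
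$$\dim H(\mathcal D_\lambda)[x]=m .$$
*More precisely, $\mathrm{sp}$ maps $H(\mathcal D_\lambda)_{(x)}$ onto $H(V_\lambda)[x]$, and there is $\delta\in\mathbf H$ such that*
$$H(V_\lambda)[x]\longrightarrow H(\mathcal D_\lambda)[x],\qquad \mathrm{sp}(\Phi)\longmapsto\delta\Phi\qquad(\Phi\in H(\mathcal D_\lambda)_{(x)})$$
*is well defined and bijective. The following are equivalent:*

1. *$x$ is critical;*
2. *$\dim H(\mathcal D_\lambda)_{(x)}>m$;*
3. *$\mathrm{sp}\big(H(\mathcal D_\lambda)[x]\big)=0$.*

The isomorphism that we construct is canonical up to one scalar. It commutes with all tame Hecke operators and with the involutions at infinity.

For $\mathrm{GL}_2$ and a newform of the given tame level, we recover the cuspidal case of [Be, Theorem 1] without using decency. For definite unitary groups, (G) and (V) always hold, so there is no condition on $n$, on the tame level or on the reduction of $\rho_x$.

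Some hypothesis on $\rho_x$ is necessary; compare [JL] for endoscopic points of $\mathrm{SL}_2$.

**Proposition 2.** *For every definite unitary group as above with $n\ge2$, there are a tame level and a regular refined system $x$, with $\rho_x$ reducible, such that $m=1$ and $\dim H(\mathcal D_\lambda)[x]\geq2$.*

#### 1.4.2. Families

Let $\mathcal V$ be a small affinoid neighborhood of $x$ in the eigenvariety, finite over a polydisc $\Omega$ of weights. Let $\mathcal N$ be the corresponding module of distribution-valued cohomology classes (§3.3).

**Theorem 3.** *Keep the hypotheses of Theorem 1. Assume that a Zariski-dense set of classical points of small slope in $\mathcal V$ have classical multiplicity at least $m$. This is automatic if $m=1$.*

*After shrinking $\Omega$, the module $\operatorname{Hom}_{\mathcal O(\Omega)}(\mathcal N,\mathcal O(\Omega))$ is free of rank $m$ over $\mathcal O(\mathcal V)$, and $\mathcal V$ is flat over $\Omega$. There are classes*
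$$\Phi_1,\dots,\Phi_m\in\mathcal N\otimes_{\mathcal O(\Omega)}\mathcal O(\mathcal V),$$
*unique up to $\mathrm{GL}_m(\mathcal O(\mathcal V))$, which specialize at every point of $\mathcal V$ to a basis of the eigenspace of that point.*

#### 1.4.3. Construction of $p$-adic $L$-functions

Suppose given a linear map $\mathrm{Ev}$ from $H(\mathcal D_\lambda)_{(x)}$ to analytic functions of a character $\sigma$. Call $\sigma$ *special* if $\Phi\mapsto\mathrm{Ev}(\Phi)(\sigma)$ factors through $\mathrm{sp}$. For $\mathrm{GL}_2$ one takes the Mellin transform. For definite $U_{n+1}\times U_n$, evaluation maps are constructed in [Di], and our theorems apply to each of the two factors.

For a classical eigenclass $\phi=\mathrm{sp}(\Phi)$, put
$$L(\phi,\sigma)=\mathrm{Ev}(\delta\Phi)(\sigma).$$
By Theorem 1 this does not depend on the lift $\Phi$. If $x$ is not critical, it takes the classical values at special characters, up to one nonzero scalar. If $x$ is critical, it vanishes at all special characters. When $\mathrm{Ev}$ is defined over $\Omega$, the classes of Theorem 3 give functions on $\mathcal V$ that interpolate these $L$-functions.

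### 1.5. Method and plan of the paper

For $\mathrm{GL}_2$ the idea is short. Near $x$ the weight parameter is a product $bc$. Here $b$ measures the failure of the Galois representation to be de Rham, and $c$ measures the distance between the two flags. On $H(\mathcal D_\lambda)_{(x)}$, the element $c$ kills the kernel of $\mathrm{sp}$, and $b$ kills the classical quotient. Flatness over weight space gives $\ker b=\operatorname{im}c$ and $\ker c=\operatorname{im}b$. So $c$ identifies the classical quotient with the eigenspace.

In general we attach to $x$ a module $M$ over a local ring of the variety $X$ of pairs of flags stable under an endomorphism. We prove a version of the preceding argument along each root hyperplane. The main step, Theorem 2.3, deduces from this that $M$ has *finite projective dimension*. That property replaces freeness.

The map to $X$ comes from [BHS]. The use of the deformed category $\mathcal O$ and of its antidominant projective follows [HHS] and [Bez]. Section 3.4 adapts the density argument of Dospinescu, Paškūnas and Schraen [DPS], and an argument of Duflo on annihilators of highest weight modules; see [St] for related affinoid results. The Fontaine operator used there is also central in the work of Pan [Pa] and Jiang [Ji].

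Section 2 contains the geometry and commutative algebra. Section 3 constructs $M$ and studies it in codimension one. Section 4 proves the results stated above.

### 1.6. Perspectives

We do not treat reducible $\rho_x$, so the Eisenstein case of [Be] is not covered. Nor do we treat repeated Frobenius eigenvalues or cohomology in several degrees. Section 2 is valid for every reductive group. The list in §1.2 reflects what we need from Galois representations.

## 2. Modules over the variety of pairs of flags

In this section $\hat G$ may be any split connected reductive group over $L$. We abbreviate "maximal Cohen–Macaulay" to MCM, and count the zero module as MCM.

### 2.1. The variety and its components

Let $\mathcal B$ be the flag variety. For $\mathcal F\in\mathcal B$, write $\mathfrak b_{\mathcal F}\supset\mathfrak n_{\mathcal F}$ for the Borel subalgebra and its nilradical. Put
$$\tilde{\mathfrak g}=\{(\psi,\mathcal F):\psi\in\mathfrak b_{\mathcal F}\},\qquad X=\tilde{\mathfrak g}\times_{\hat{\mathfrak g}}\tilde{\mathfrak g}=\{(\psi,\mathcal F,\mathcal G)\}.$$
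Let $y,z:X\to\mathfrak t^*$ be the images of $\psi$ in $\mathfrak b_{\mathcal F}/\mathfrak n_{\mathcal F}$ and $\mathfrak b_{\mathcal G}/\mathfrak n_{\mathcal G}$. Roots are viewed as functions on $X$ through $y$.

The locus where $(\mathcal F,\mathcal G)$ is conjugate to $(w\hat B,\hat B)$ is a vector bundle over an orbit, hence smooth. Let $X_w$ be its closure. On $X_w$ we have $z=wy$. We quote two facts.

**(X1)** ([BHS, §2], [BR, Theorem 2.2.1].) The scheme $X$ is a reduced local complete intersection with trivial dualizing sheaf. Its components $X_w$ are normal and Cohen–Macaulay. The fibers of $y$ have codimension $\dim\mathfrak t$, so MCM sheaves on $X$ are flat over $\mathfrak t^*$. The components of $y^{-1}(0)$ are the closures $Z_w$ of the loci where $\psi\in\mathfrak n_{\mathcal F}\cap\mathfrak n_{\mathcal G}$ and the flags are in position $w$.

**(X2)** ([BR, §1 and Theorem 2.2.1].) Let $\mathsf O_w$ and $\Omega_w$ be the structure sheaf and the dualizing sheaf of $X_w$. For derived convolution on $\tilde{\mathfrak g}\times\tilde{\mathfrak g}$, we have $\mathsf O_v*\mathsf O_{v'}\simeq\mathsf O_{vv'}$ when the lengths add. The inverse of $\mathsf O_{v^{-1}}$ is $\Omega_v$.

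Put $\mathrm{Inv}(w)=\{\alpha>0:w\alpha<0\}$. Where no root vanishes, the $X_w$ are disjoint graphs of isomorphisms. Near the generic point of a hyperplane $\alpha=0$, the element $\psi$ determines a Levi subalgebra of semisimple rank one, and the local geometry is that of $\mathfrak{gl}_2$. It is as follows.

**(X3)** Let $\alpha\in\mathrm{Inv}(w)$ and $w'=ws_\alpha$, and localize $\mathfrak t^*$ at the prime $(\alpha)$. Then $X_w$ meets no other component than $X_{w'}$, and $X_{w'}$ is the graph of an isomorphism. The scheme $X_w$ is regular, and locally on it
$$\alpha=bc .$$
The equation $b=0$ says that $\psi$ is central in the Levi subalgebra. The equation $c=0$ defines $X_w\cap X_{w'}$, which is also the divisor $\alpha=0$ of $X_{w'}$.

Indeed, for $\mathfrak{gl}_2$ the two flags are lines $\ell,\ell'$ in a plane $V$. On the component where generically $\ell\neq\ell'$, the map $\psi-y_2$ factors through a map $b:V/\ell'\to\ell$. If $c:\ell\to V/\ell'$ is the projection, then $bc=y_1-y_2$.

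For $\alpha\in\mathrm{Inv}(w)$, let $D_\alpha\subset X_w$ be the prime divisor obtained as the closure of $c=0$. For a positive root $\alpha\notin\mathrm{Inv}(w)$, the divisor of $\alpha$ on $X_w$ is prime.

### 2.2. Adding one component at a time

Fix a point $(0,\mathcal F_x,\mathcal G_x)\in X(L)$, and let $A$ be its completed local ring. Let $S$ be the completed local ring of $\mathfrak t^*$ at $0$, with maximal ideal $\mathfrak m_S$ and fraction field $Q$. A bar denotes reduction modulo $\mathfrak m_S$. The pair $(y,z)$ makes $A$ an algebra over
$$E=S\otimes_{S^W}S .$$
We regard $E$ as an $S$-algebra through $y$. Then $E\otimes_SQ=\prod_{w}Q$, the factor $w$ being given by $z=wy$.

Choose a total order $\preceq$ on $W$ refining the Bruhat order. If $M$ is an $E$-module without $S$-torsion, $M\otimes_SQ$ is a direct sum indexed by $W$. Let $M_w$, $M_{\prec w}$ and $M_{\preceq w}$ be the images of $M$ in the indicated partial sums. Put
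$$M'_w=\ker(M_{\preceq w}\to M_{\prec w})\subset M_w,\qquad C_w=M_w/M'_w .$$
Then
$$M_{\preceq w}=M_{\prec w}\times_{C_w}M_w. \tag{1}$$
For $M=A$ we write $\omega_w=A'_w$ and $\partial_w=A_w/\omega_w$. The ring $A_w$ is the completed local ring of $X_w$, or zero.

**Lemma 2.1.** *The rings $A_{\preceq w}$ are MCM over $A$. We have*
$$\Omega_w\simeq\mathcal O_{X_w}\Big(-\sum_{\alpha\in \mathrm{Inv}(w)}D_\alpha\Big),$$
*and $\omega_w$ is the completion of this ideal.*

*Proof.* We argue with sheaves on $X$, using the same notation, and then complete. Let $\mathcal K_{\preceq w}$ and $\mathcal K_{\prec w}$ be the ideals of functions that vanish on all components other than the indicated ones. Their quotient is an ideal of $\mathsf O_w$.

Let $\pi_w$ be the product of the positive roots outside $\mathrm{Inv}(w)$. For each of these roots, $ws_\alpha\succ w$. By (X3) and flatness, our ideal is therefore contained in $\pi_w\mathsf O_w$.

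It also contains $\pi_w$. Indeed, the equivariant cohomology class of the Schubert variety of $w$ is represented by a polynomial in $(y,z)$. This polynomial vanishes on $z=vy$ unless $v\le w$, and equals $\pm\pi_w$ on $z=wy$.

Thus $\mathcal K_{\preceq w}/\mathcal K_{\prec w}\simeq\mathsf O_w$, so all subquotients of this filtration are MCM. Apply $\mathcal Hom(\cdot,\mathcal O_X)$, which is exact on MCM sheaves and preserves them. The dual of $\mathcal K_{\preceq w}$ is then an MCM quotient of $\mathcal O_X$ with the same generic support. It is therefore $(\mathcal O_X)_{\preceq w}$.

It follows that $(\mathcal O_X)'_w\simeq\mathcal Hom(\mathsf O_w,\mathcal O_X)=\Omega_w$. This ideal of $\mathsf O_w$ is reflexive, and (X3) identifies it in codimension one. $\square$

### 2.3. A family of Cohen–Macaulay ideals

For $\nu$ in the real span of the roots, define a divisor on $X_w$ by
$$D(\nu)=\sum_{\alpha\in\mathrm{Inv}(w)}\big\lceil\langle\nu,\alpha^\vee\rangle\big\rceil\,D_\alpha .$$

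**Lemma 2.2.** *If $\nu$ is an integral weight, $D(\nu)$ is Cartier. For every real $\nu$, the sheaf $\mathcal O_{X_w}(-D(\nu))$ is MCM.*

*Proof.* Let $\nu$ be integral, and fix $\mathcal G=\hat B$, as we may by equivariance. The line bundle of weight $\nu$ on $\mathcal B$ has a semi-invariant trivialization on the Bruhat cell of $w$. The divisor of its pullback to $X_w$ is supported on the $D_\alpha$. By (X3), the multiplicity of $D_\alpha$ is the degree of the bundle on the invariant curve joining $w$ to $ws_\alpha$. That degree is $\langle\nu,\alpha^\vee\rangle$. This proves the first assertion.

Now let $\nu$ be real, and let $\hat\varrho$ be the half-sum of the positive roots. Subtracting a small positive multiple of $\hat\varrho$ moves $\nu$ into an open alcove without changing $D(\nu)$. Translating by the root lattice changes $D(\nu)$ by a Cartier divisor. So we may assume $0<|\langle\nu,\alpha^\vee\rangle|<1$ for all $\alpha$.

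Choose $v'\in W$ with $v'\nu$ dominant, and write $w=vv'$. Then $D(\nu)$ is the sum of those $D_\alpha$ for which $v'\alpha>0$. We show that
$$\mathcal S=\Omega_v*\mathsf O_{v'}$$
is an MCM sheaf isomorphic to $\mathcal O_{X_w}(-D(\nu))$.

For a simple reflection $s$ with root $\gamma$, Lemma 2.1 gives an exact sequence
$$0\to\Omega_s\to\mathsf O_s\to\mathsf O_1/\gamma\to0 .$$
By (X2), $\Omega_u*\mathsf O_s=\Omega_{us}$ if $us<u$. Otherwise this sequence shows that $\Omega_u*\mathsf O_s$ is a successive extension of $\Omega_{us}$, $\Omega_u$ and $\Omega_u[1]$. By induction on the length of $v'$, the complex $\mathcal S$ is a successive extension of objects $\Omega_u[i]$ with $i\ge0$.

Similarly, $\Omega_s*\mathsf O_u$ is either $\mathsf O_{su}$ or a successive extension of $\mathsf O_u[-1]$, $\mathsf O_u$ and $\mathsf O_{su}$. So $\mathcal S$ is also a successive extension of objects $\mathsf O_u[i]$ with $i\le0$.

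The first description places $\mathcal S$ in degrees $\le0$. The second places it in degrees $\geq 0$ and gives it depth at least $\dim X$ at every closed point. Hence $\mathcal S$ is an MCM sheaf. It equals $\mathsf O_w$ where no root vanishes, so it is reflexive of rank one on $X_w$.

It remains to find its divisor. A positive root outside $\mathrm{Inv}(w)$ contributes only a principal divisor. Let $\alpha\in\mathrm{Inv}(w)$, and localize at $(\alpha)$.

- If $v'\alpha>0$, then $X_{v'}$ is a graph and $v'\alpha\in\mathrm{Inv}(v)$. So $\mathcal S=\mathcal O_{X_w}(-D_\alpha)$ there.
- If $v'\alpha<0$, then $-v'\alpha\notin\mathrm{Inv}(v)$, and $\Omega_v$ is the structure sheaf of a graph. So $\mathcal S=\mathsf O_w$ there. $\square$

### 2.4. A criterion for finite projective dimension

We use two standard facts about a Cohen–Macaulay local ring $R$ and a nonzero MCM module $Z$; see [BrH].

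**(C1)** If $N$ has finite projective dimension, then $\operatorname{Tor}_i^R(N,Z)=0$ for $i>0$, and $N\otimes Z$ has the same depth as $N$. If $R$ is Gorenstein, then also $\operatorname{Ext}^i_R(Z,N)=0$ for $i>0$. In that case the natural map $N\otimes Z\to\operatorname{Hom}_R(Z^*,N)$ is bijective, by induction on the projective dimension of $N$.

**(C2)** If a proper ideal $\omega$ is a canonical module, then $\operatorname{Ext}^1_R(Z,\omega)=0$, and $R/\omega$ is Gorenstein of dimension $\dim R-1$.

**Theorem 2.3.** *Let $M$ be an $A$-module that is finite free over $S$. Assume, for every $w$, that:*

*(a) $M_{\preceq w}$, $M_w$ and $M'_w$ are free over $S$;*

*(b) the inclusion $\omega_wM_w\subset M'_w$ is an equality at every height one prime of $S$;*

*(c) the surjection $M_{\prec w}\otimes_{A_{\prec w}}\partial_w\to C_w$ is bijective at every height one prime of $S$.*

*Then $M$ has finite projective dimension over $A$.*

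*Proof.* We prove by induction on $w$ that $M_{\preceq w}$ has finite projective dimension over $A_{\preceq w}$. Indices with $A_w=0$ can be skipped. The first remaining index is the relative position of $\mathcal F_x$ and $\mathcal G_x$. For it, $A_{\preceq w}=A_w$ is regular, so the claim holds.

Take a later index $w$, and write $N=M_w$, $C=C_w$, $\partial=\partial_w$.

*Step 1: a filtration.* Choose an integer $e$ that is at least $\langle\hat\varrho,\alpha^\vee\rangle$ for all $\alpha$. For $j\ge0$, let $\mathfrak a_j\subset A_w$ be the ideal of $D(j\hat\varrho/e)$. Let $\delta_w$ be a local equation of $D(\hat\varrho)$. It is not a unit, because the section of weight $\hat\varrho$ that defines it vanishes on the boundary of the Bruhat cell. We have
$$\mathfrak a_0=A_w,\qquad\mathfrak a_1=\omega_w,\qquad\mathfrak a_i\mathfrak a_j\subset\mathfrak a_{i+j},\qquad\mathfrak a_{j+e}=\delta_w\mathfrak a_j .$$
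In particular $\partial\ne0$, and $\partial$ is Gorenstein by (C2). By Lemma 2.2, each $\mathfrak q_j=\mathfrak a_j/\mathfrak a_{j+1}$ is an MCM $\partial$-module.

Put $N_j=\bigcap_{\mathfrak p}(\mathfrak a_jN)_{\mathfrak p}$, where $\mathfrak p$ runs over the height one primes of $S$. By (a) and (b), $N_0=N$ and $N_1=M'_w$. Also $\mathfrak a_iN_j\subset N_{i+j}$ and $N_{j+e}=\delta_wN_j$. Thus both filtrations are separated and complete.

*Step 2: $C$ has finite projective dimension over $\partial$.* The kernel $Z$ of $A_{\prec w}\to\partial$ is MCM. By (C1) and the induction hypothesis, $M_{\prec w}\otimes Z$ is free over $S$ and the higher Tor groups vanish.

The module $\operatorname{Tor}_1^{A_{\prec w}}(M_{\prec w},\partial)$ is an $S$-torsion submodule of $M_{\prec w}\otimes Z$, so it is zero. Hence $M_{\prec w}$ and $\partial$ are Tor-independent, and $M_{\prec w}\otimes\partial$ has projective dimension at most one over $S$. This module has no nonzero submodule supported in codimension two, so by (c) it equals $C$.

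Choose a finite free resolution $\mathsf F_\bullet$ of $M_{\prec w}$. We have shown that $\mathsf F_\bullet\otimes\partial$ resolves $C$.

*Step 3: multiplication induces isomorphisms*
$$f_j:C\otimes_\partial\mathfrak q_j\longrightarrow N_j/N_{j+1}.$$
Let $\phi\in\mathfrak q_j^*=\operatorname{Hom}_\partial(\mathfrak q_j,\partial)$. Since $\operatorname{Ext}^1_{A_w}(\mathfrak a_j,\omega_w)=0$, it lifts to a map $\mathfrak a_j\to A_w$. This lift is multiplication by some $g\in A_w\otimes_SQ$ with $g\mathfrak a_j\subset\mathfrak a_0$ and $g\mathfrak a_{j+1}\subset\mathfrak a_1$.

Therefore $gN_j\subset N_0$ and $gN_{j+1}\subset N_1$. If $\phi=0$, then $gN_j\subset N_1$. We obtain a well-defined map
$$N_j/N_{j+1}\longrightarrow\operatorname{Hom}_\partial(\mathfrak q_j^*,C).$$
Its composite with $f_j$ is the natural map of (C1), which is bijective by Step 2.

So $f_j$ is split injective, and its cokernel embeds in $N_j/N_{j+1}$. The cokernel vanishes at every height one prime, by the definition of $N_j$. It is then zero, by the definition of $N_{j+1}$.

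*Step 4: lifting and gluing.* Step 3 says that $\operatorname{gr}N=C\otimes_\partial\operatorname{gr}A_w$. By (C1), the complex $(\mathsf F_\bullet\otimes\partial)\otimes_\partial\operatorname{gr}A_w$ is a finite free resolution of $\operatorname{gr}N$. All its generators have degree zero.

Lift the generators of its first term to $N$. By completeness this gives a surjection from a free module, and the graded module of its kernel is the kernel of the graded map. Repeating, we get a finite free resolution $\mathsf F'_\bullet$ of $N$ over $A_w$ with $\mathsf F'_\bullet\otimes\partial=\mathsf F_\bullet\otimes\partial$.

By (1), applied to $A$ and to $M$, the fiber product of $\mathsf F_\bullet$ and $\mathsf F'_\bullet$ over this common quotient is a finite free resolution of $M_{\preceq w}$ over $A_{\preceq w}$. $\square$

### 2.5. The fiber above the origin

Let $\delta\in A$ be a local equation of the reduced complement of the open orbit in $\mathcal B\times\mathcal B$. It vanishes on $X_w$ for $w\ne w_0$, so $\delta\in\omega_{w_0}$. It is a unit exactly when $\mathcal F_x$ and $\mathcal G_x$ are in general position. Let $(\psi)$ be the ideal generated by the coordinates of $\psi$; it contains $\mathfrak m_S$.

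**Lemma 2.4.** *Let $M$ be finite free over $S$ and of finite projective dimension over $A$. Then $\delta^2$ induces an isomorphism from $M/(\psi)M$ onto the submodule $\bar M[\psi]$ of elements of $\bar M$ killed by $(\psi)$.*

*Proof.* Inside the smooth variety of triples with $\psi\in\mathfrak b_{\mathcal G}$, the scheme $y^{-1}(0)$ is defined by the vanishing of $\psi$ in $\hat{\mathfrak g}/\mathfrak n_{\mathcal F}$. By dimension, these equations form a regular sequence. They are obtained from the coordinates of $\psi$ by the square matrix of $\mathfrak b_{\mathcal G}\to\hat{\mathfrak g}/\mathfrak n_{\mathcal F}$.

For fixed $\mathcal G$, the determinant of this matrix is a nonzero semi-invariant section of the anticanonical bundle of $\mathcal B$. Hence it is $\delta^2$ up to a unit. The transition determinant between two regular sequences generates the annihilator [BrH, §2.3]; that is,
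$$\operatorname{Hom}_{\bar A}(\bar A/(\psi),\bar A)=\delta^2\bar A\simeq\bar A/(\psi).$$

The module $\bar A/(\psi)$ is MCM over the Gorenstein ring $\bar A$. Splicing a free resolution of it with the dual complex gives a doubly infinite exact complex of free modules
$$\cdots\to\bar A^{h}\xrightarrow{\ \psi\ }\bar A\xrightarrow{\ \delta^2\ }\bar A\xrightarrow{\ \psi\ }\bar A^{h}\to\cdots .$$
By induction on projective dimension, it stays exact after tensoring with any module of finite projective dimension. This applies to $\bar M$, because $A$ and $M$ are flat over $S$. $\square$

**Lemma 2.5.** *We have $\omega_{w_0}\bar A_{w_0}=\delta\bar A_{w_0}$.*

*Proof.* Let $\bar X_{w_0}$ be the fiber of $X_{w_0}$ at $y=0$. Let $\mathcal J$ be the image in its structure sheaf of the ideal of functions vanishing on all $X_w$ with $w\neq w_0$.

Given $w\ne w_0$, choose a simple root $\gamma$ with $w\gamma>0$. Consider the minimal parabolic subalgebra of type $\gamma$ containing $\mathfrak b_{\mathcal F}$. At the generic point of $Z_w$, the image of $\psi$ in its Levi quotient is not central.

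On the open subset of $X$ where that image is not central, exchanging its two eigenlines defines an involution $s$. It exchanges $X_{w_0}$ with $X_{w_0s_\gamma}$, and it is the identity on the subscheme $\gamma=0$. Let $g$ be a germ at the generic point of $Z_w$ that vanishes on all components but $X_{w_0}$. On $X_{w_0}$ we have $g=g-s^*g\in(\gamma)$. So $\mathcal J$ vanishes at this point.

The scheme $\bar X_{w_0}$ has no embedded points, and is generically reduced along $Z_{w_0}=\mathcal B\times\mathcal B$. Hence $\mathcal J$ injects into $\mathcal O_{Z_{w_0}}$. Its image contains $\delta$ and vanishes outside the open orbit. So $\delta$ generates $\mathcal J$. $\square$

## 3. Distribution-valued cohomology and the eigenvariety

From now on $x$ is as in Theorem 1.

### 3.1. Families of Verma modules

Regard $y$ as the tautological element of $\mathfrak t^*\otimes S$. Let $\mathscr O$ be the category of finitely generated $U(\mathfrak g)\otimes S$-modules $V=\bigoplus_\mu V_{[\mu]}$ with two properties. The sum is over algebraic weights, with $\mathfrak t$ acting on $V_{[\mu]}$ by $\mu+y$. The positive root vectors of $\mathfrak g$ act locally nilpotently.

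Define $\mu_w$ by
$$\mu_w+\varrho=w^{-1}w_0(\lambda+\varrho).$$
Then $\mu_{w_0}=\lambda$, and a positive root $\alpha$ lies in $\mathrm{Inv}(w)$ exactly when $\alpha(\mu_w+\varrho)>0$. Let $\Delta_w$ be the Verma module of highest weight $\mu_w+y$, and $\nabla_w$ its contragredient over $S$.

The simple module $\bar\Delta_1$ has a projective cover $P$ in $\mathscr O$. It has a Verma flag in which each $\Delta_w$ occurs once, and this flag can be arranged according to $\preceq$, with $\Delta_{w_0}$ as a submodule [So, Fi]. The center of $U(\mathfrak g)$ gives an action of $E$ on $P$, with $z=wy$ on $\Delta_w$. Thus, in the notation of §2.2, $P_{\preceq w}$ is free over $S$ and $P'_w\simeq\Delta_w$.

The head of $\bar\nabla_w$ is $\bar\Delta_1$. By projectivity and Nakayama's lemma, $P$ maps onto $\nabla_w$, so $P_w\simeq\nabla_w$. Let $\iota:\Delta_w\to\nabla_w$ be the inclusion $P'_w\subset P_w$. For $w=w_0$ it is bijective on the highest weight space, so the image of $\bar\iota$ is $V_\lambda$.

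### 3.2. Cohomology with coefficients attached to $\mathscr O$

Let $V\in\mathscr O$ be killed by a power of $\mathfrak m_S$. Put $e^y(a)=\exp(y(\log a))$ for $a\in T$, with $\log p=0$. Then $B$ acts on $V$, with $T$ acting on $V_{[\mu]}$ by $\mu e^y$. Define
$$\mathcal D(V)=\big(D(IB)\otimes_{U(\mathfrak g)}V\big)_B ,$$
where $D(IB)$ is the space of compactly supported distributions. The monoid $IT^+I$ acts on $\mathcal D(V)$, and $\mathcal D(\bar\Delta_w)=\mathcal D_{\mu_w}$.

This is the construction of Orlik and Strauch, and it is exact [OS, AS]. Indeed, $\mathcal D(V)$ is the coadmissible module $(D(I)\otimes_{U(\mathfrak g)}V)_{B\cap I}$. A cofinal family of Banach completions of $D(I)$ is flat over $U(\mathfrak g)$, and over each of them $B\cap I$ acts through a finite quotient.

**Proposition 3.1.** *The formula*
$$\mathcal H(V)=\varprojlim_jH\big(\mathcal D(V/\mathfrak m_S^jV)\big)_{(x)}$$
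*defines an exact $S$-linear functor from $\mathscr O$ to finite $S$-modules with an action of $\mathbf H$. It sends $S$-free objects to free modules. Moreover $\mathcal H(V_\lambda)=H(V_\lambda)[x]$.*

*Proof.* Choose a strictly contracting $a\in T^+$, and put $u=U_a-x(U_a)$. Consider the $L[u]$-modules that are the direct sum of a finite-dimensional part where $u$ is nilpotent and a part where $u$ is bijective. This class is stable under kernels, cokernels and extensions, and taking the nilpotent part is exact on it.

The class contains every $H^i_c(Y,\mathcal D_\mu)$, by the existence of slope decompositions [Ha]. An object $V$ of finite length is obtained from Verma modules by finitely many cokernels and extensions. So the class contains every $H^i_c(Y,\mathcal D(V))$. The generalized $x$-eigenspaces are therefore finite-dimensional and fit into long exact sequences.

They vanish for $i\ne d$. For $\mathrm{GL}_2$ we have $H^0_c=0$, while $H^2_c$ is right exact and is Eisenstein on the $\mathcal D_\mu$ [PS].

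In the other cases, take a small uniform subgroup $I'$ as in (V). Compactly supported cohomology at level $K^pI'$ is computed, for all coefficients, by a perfect complex over $\mathcal O_L[[I']]$. By (V), a minimal model of its $\bar{\mathfrak m}$-part is a single finite free module $\mathsf M$ in degree $d$. This gives the vanishing. It also gives an inclusion
$$\mathcal H(V)\subset\mathsf M\otimes_{\mathcal O_L[[I']]}\mathcal D(V) \tag{2}$$
for $V$ of finite length, compatible with tame Hecke operators.

Exactness passes to all of $\mathscr O$ by the Artin–Rees lemma. Finiteness follows from Nakayama's lemma. Freeness follows because $\mathcal H$ preserves regular sequences.

Finally, $\mathcal D(V_\lambda)$ is dual to the locally algebraic functions. Since $U_a$ improves the radius on which such a function is algebraic, $\mathcal H(V_\lambda)=H(V_\lambda)_{(x)}$. This space is a subquotient of a sum of spaces $\pi_f^{K^pI}$. The tame operators in $\mathbf H$ act on these by scalars. The $U_a$ act semisimply, because $\pi_p$ is a subquotient of a principal series with regular character. So $H(V_\lambda)_{(x)}=H(V_\lambda)[x]$. $\square$

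Put $M=\mathcal H(P)$. By §3.1 and Proposition 3.1,
$$M_{\preceq w}=\mathcal H(P_{\preceq w}),\qquad M_w=\mathcal H(\nabla_w),\qquad M'_w=\mathcal H(\Delta_w), \tag{3}$$
and these modules are free over $S$. Let $\mathbb T$ and $\mathbb T_w$ be the $S$-algebras generated by $\mathbf H$ in $\operatorname{End}(M)$ and $\operatorname{End}(M_w)$. Then $\mathbb T$ is local, finite over $S$, and contained in $\prod_w\mathbb T_w$.

### 3.3. Local pieces of the eigenvariety and their flags

We recall the standard construction [Ha, BC1]. Suppose $M_w\ne0$. Let $y$ vary in a small polydisc $\Omega$ around $0$, and consider the family of weights $\mu_we^y$. Riesz theory cuts out a finite direct summand $\mathcal N_w$ of the cohomology of this family, whose completion at $0$ is $\mathcal H(\Delta_w)$. Since only the degree $d$ contributes, $\mathcal N_w$ is projective and commutes with specialization when $\Omega$ is small.

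Let $\mathcal V_w$ be the affinoid of the algebra generated by $\mathbf H$ on $\mathcal N_w$. Its only point above $0$ is $x$, and its completed local ring there is $\mathbb T_w$. For $w=w_0$ these are the objects $\mathcal N$ and $\mathcal V$ of the introduction.

The points of sufficiently regular dominant weight are Zariski-dense in $\mathcal V_w$. They are classical, regular, crystalline and non-critical, because their slopes are small. Hence $\mathcal V_w$ is reduced [Ch1, Proposition 3.9], and near $x$ it carries a family of Galois representations. At these classical points the family is strictly trianguline, with parameters
$$\eta_i=\big((\mu_we^y\chi)\circ e_i\big)\,\varepsilon^{1-i},\qquad\text{where }\chi(a)=U_a^{-1}. \tag{4}$$
By density, the $\tau$-Sen weights of the family are $e_i((\mu_w+y)_\tau)+1-i$.

**Proposition 3.2.** *Let $\mathcal F_x$ be the Frobenius flag of $x$ and $\mathcal G_x$ its Hodge flag. Let $A$ be the completed local ring of $X$ at $(0,\mathcal F_x,\mathcal G_x)$. There is a local homomorphism $A\to\mathbb T$ under which the action of $E$ on $M$ is the one coming from $P$.*

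*Proof.* *The Galois representation.* The families above define a pseudocharacter with values in $\prod_w\mathbb T_w$. By Chebotarev's theorem it takes values in the closed subring $\mathbb T$. Since $\rho_x$ is absolutely irreducible, it is the trace of a representation $\rho_{\mathbb T}$. In the symplectic and orthogonal cases, the pairing on $\rho_x$ lifts with the same sign, by equality of traces and Schur's lemma.

*The triangulation.* Fix $v\mid p$. Let $\mathcal R$ denote the Robba ring and $t$ Fontaine's element. The characters (4) depend on $w$ only through algebraic characters, so the modules $\mathcal R(\eta_i)[1/t]$ do not depend on $w$.

We claim that for each Artinian quotient $\Lambda$ of $\mathbb T$, the module $\mathcal M_\Lambda=D_{\rm rig}(\rho_\Lambda)[1/t]$ has a unique filtration with graded pieces $\mathcal R_\Lambda(\eta_i)[1/t]$. The argument follows [BHS, §3.7]. Regularity of $x$ gives $H^0(\mathcal R_L(\eta_i/\eta_j)[1/t])=0$ for $i\ne j$, which implies uniqueness.

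By [KPX, Corollary 6.3.10], such a filtration exists locally on a proper birational modification of a neighborhood of $x$ in each $\mathcal V_w$. By the theorem on formal functions, $\mathbb T$ embeds in a product of completed local rings of these modifications. Chevalley's lemma then reduces us to the case where $\Lambda$ embeds in a finite algebra $\Lambda'$ over which the filtration exists.

For a finite $\Lambda$-module $Z$, put $h(Z)=H^0(\mathcal M_\Lambda(\eta_1^{-1})\otimes_\Lambda Z)$. This functor is left exact, and $\dim h(L)=1$. So $\dim h(Z)\le\dim Z$, and equality passes to submodules and quotients. Equality holds for $\Lambda'$, hence for $\Lambda$. Therefore $h(\Lambda)\to h(L)$ is onto. A lift of a generator spans a direct summand $\mathcal R_\Lambda(\eta_1)[1/t]$, and the claim follows by induction on the quotient.

*The two flags.* We use Fontaine's almost de Rham theory ([Fo], [BHS, §§3.1–3.3]), and pass to the limit over $\Lambda$. For each $\tau$ it gives a free $\mathbb T$-module $\mathbf D_\tau$ of rank $n$, with an endomorphism $\psi$ and a $\psi$-stable filtration $\mathrm{Fil}^\bullet$ by direct summands.

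Over each $\Lambda$, this module consists of the vectors of $D_{\rm dif}(\rho_\Lambda)_\tau$ on which the cyclotomic Galois group acts unipotently. The map $\psi$ is the restriction of the infinitesimal generator $\Theta$ of that action, and
$$D^+_{\rm dif}(\rho_\Lambda)_\tau=\sum_ht^{-h}\,\mathrm{Fil}^h\otimes_{F_v}F_v(\mu_{p^\infty})[[t]]. \tag{5}$$

The triangulation gives a $\psi$-stable flag $\mathcal F$, and the filtration gives a flag $\mathcal G$. When there is a pairing, $\psi$ preserves it infinitesimally and both flags are self-dual; for $\mathcal F$ this follows from uniqueness. After a choice of bases we get a point of $X(\mathbb T)$. Its reduction is $(0,\mathcal F_x,\mathcal G_x)$, because $\rho_x$ is de Rham.

By (4), $\psi$ acts on $\operatorname{gr}\mathcal F$ by the weight variable $y$. On $\operatorname{gr}\mathcal G$ it acts by the Sen weights minus their values at $x$, these values being listed in increasing order. So $z=wy$ in $\mathbb T_w$. The two actions of $E$ thus agree on every $M_w$, hence on $M$. $\square$

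### 3.4. Compatibility along a root hyperplane

Fix $w$ and $\alpha\in\mathrm{Inv}(w)$. Put $\mathfrak p=\alpha S$ and $k=\alpha(\mu_w+\varrho)>0$. Let $V$ be the image of $\iota:\Delta_w\to\nabla_w/\alpha\nabla_w$.

**Proposition 3.3.** *The ideal $(b)$ of (X3) kills $\mathcal H(V)_{\mathfrak p}$.*

When $\alpha$ is not simple, dominant weights are not Zariski-dense in the hyperplane that concerns us. We therefore start from a simple root.

For a positive root $\beta$, let $H_\beta=\{\mu:\beta(\mu+\varrho)=k\}$. Choose positive roots $\alpha_0,\dots,\alpha_l=\alpha$, with $\alpha_0$ simple, each obtained from the preceding one by a simple reflection. Let $\Xi$ be the set of dominant algebraic weights in $H_{\alpha_0}$. This hyperplane contains a dot conjugate of $\mu_w$, so $\Xi$ is $p$-adically dense in a full affine lattice of it.

Let $\mathfrak g^\circ\subset\mathfrak g$ be a Chevalley $\mathcal O_L$-lattice. Fix an integer $N\ge0$, and let $\hat U$ be the $p$-adic completion of $U(p^N\mathfrak g^\circ)$, with $p$ inverted. For $u\in U(\mathfrak g)$, let $\mathrm{HC}(u)(\mu)$ be the coefficient of $v_\mu$ in $uv_\mu$, where $v_\mu$ is a highest weight vector of weight $\mu$. This map extends continuously to $\hat U$. Its values are analytic functions on the polydisc $\mathbb B$ of weights bounded by $p^N$ on $\mathfrak t\cap\mathfrak g^\circ$.

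**Lemma 3.4.** *Let $J$ be the two-sided ideal of elements of $\hat U$ that kill $V_{\lambda'}$ for all $\lambda'\in\Xi$. Then $\mathrm{HC}(J)$ vanishes on $H_\alpha\cap\mathbb B$.*

*Proof.* The common zero locus $\mathcal Z$ of $\mathrm{HC}(J)$ contains $\Xi$, hence $H_{\alpha_0}\cap\mathbb B$. Let $\gamma$ be a simple root, and let $\mu\in\mathcal Z$ satisfy $s:=\gamma(\mu+\varrho)\notin\mathbb Z$. We show that $s_\gamma\cdot\mu=\mu-s\gamma^\vee$ lies in $\mathcal Z$.

Let $\mathsf e,\mathsf f\in\mathfrak g$ be the corresponding root vectors. Let $q_u(j)$ be the coefficient of $\mathsf f^jv_\mu$ in $u\mathsf f^jv_\mu$, computed in the Verma module. Take a PBW basis with the other negative root vectors on the left and the other positive ones on the right. Only the monomials $u=\mathsf f^rh\,\mathsf e^r$ with $h\in U(\mathfrak t)$ contribute, and for them
$$q_u(j)=h\big(\mu-(j-r)\gamma^\vee\big)\prod_{i=0}^{r-1}(j-i)(s-j+i).$$
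This is a polynomial in $(\mu,j)$ with integral coefficients, of degree at most that of $u$. So for $u\in\hat U$, the function $q_u$ is analytic on $|j|\le p^N$. The formula also gives
$$q_u(s)=\mathrm{HC}(u)(s_\gamma\cdot\mu).$$

For $u\in J$ and $j\in\mathbb N$ we have
$$0=\mathrm{HC}(\mathsf e^ju\mathsf f^j)(\mu)=q_u(j)\prod_{i=1}^ji(s-i).$$
The product is nonzero. So $q_u$ has infinitely many zeros and vanishes identically. Thus $s_\gamma\cdot\mu\in\mathcal Z$.

If $\alpha_{i+1}=s_\gamma\alpha_i$, then $\gamma\neq\alpha_i$. So the points with $s\notin\mathbb Z$ are Zariski-dense in $H_{\alpha_i}\cap\mathbb B$. The lemma follows by induction on $i$. $\square$

Let $V_j$ be the image of $V$ in $\nabla_w/(\alpha,\mathfrak m_S^j)$. We let $\mathfrak g$ act on functions on $I$ by right derivation.

**Lemma 3.5.** *Let $\theta\in D(I)$ vanish on every function that is locally a matrix coefficient of some $V_{\lambda'}$ with $\lambda'\in\Xi$. Then $\theta$ vanishes on the image of every $\mathfrak g$-linear map $\phi:V_j\to C^{\rm la}(I,L)$.*

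*Proof.* Let $v\in V_j$ be a weight vector. Take $N$ so large that, for every $g\in I$, the linear form $u\mapsto\phi(uv)(g)$ is bounded on $U(p^N\mathfrak g^\circ)$. Take a Lie lattice $\mathfrak L$ of $G_p$ inside $p^{N+2}\mathfrak g^\circ$, so small that $\phi(v)$ is given by its Taylor series on each coset $g\exp\mathfrak L$.

The series
$$u_g=\sum_{r\ge0}\frac1{r!}\int_{\mathfrak L}\xi^r\,d\theta(g\exp\xi)$$
converges in $\hat U$, and $u_g\in J$ by hypothesis. The integral of $\phi(v)$ over $g\exp\mathfrak L$ is the value of the above linear form at $u_g$. So it suffices to show that $u_gv=0$ in the completion of $U(\mathfrak g)v$ for the lattice $U(p^N\mathfrak g^\circ)v$.

This lattice is graded by weights, with finitely generated pieces. The completion therefore embeds in the product of the weight spaces. Write $v=u'v_0$, where $v_0$ generates the highest weight space of $\nabla_w/(\alpha,\mathfrak m_S^j)$.

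A weight vector of a contragredient Verma module is zero if all its images under $U(\mathfrak g)$ have zero highest weight component. For $u''\in U(\mathfrak g)$, that component of $u''u_gv$ is
$$\mathrm{HC}(u''u_gu')(\mu_w+y)\,v_0 .$$
It vanishes by Lemma 3.4, since $\alpha(y)=0$ here. $\square$

*Proof of Proposition 3.3.* For $\mathrm{GL}_2$, the module $V$ is $V_\lambda\otimes S/\alpha$, a twist of $V_\lambda$ by a character of the determinant. On $\mathcal H(V)$ the Galois representation is then a twist of $\rho_x$ by a character. So $\psi$ is scalar, and $b=0$. We now treat the other groups.

*Step 1: passage to the Zariski closure of classical points.* By (G) and (V), the universal pseudodeformation ring $R$ of the reduction of $\rho_x$ acts on the module $\mathsf M$ of (2). Let $\mathfrak X$ be its rigid generic fiber [Ch2].

A power of the maximal ideal of $R$ acts by matrices with entries in the maximal ideal of $\mathcal O_L[[I']]$. For each of the standard norms on $D(I')$, that ideal is bounded by a constant less than $1$. So the action extends to $\mathcal O(\mathfrak X)$, which acts by matrices with entries in $D(I')$.

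Let $\mathfrak Y\subset\mathfrak X$ be the reduced Zariski closure of the points occurring in the spaces $\mathsf M\otimes(V_{\lambda'}\otimes\sigma)$, with $\lambda'\in\Xi$ and $\sigma$ smooth of finite dimension. These are spaces of interior cohomology, on which the Hecke operators act semisimply.

A function $f\in\mathcal O(\mathfrak X)$ vanishing on $\mathfrak Y$ therefore kills them. Hence its matrix entries kill all the $V_{\lambda'}\otimes\sigma$. The continuous dual of $\mathcal D(V_j)$ consists of maps $\phi$ as in Lemma 3.5. Applying that lemma to the right translates of the entries shows that they kill $\mathcal D(V_j)$. By (2), $f$ kills every $\mathcal H(V_j)$, hence $\mathcal H(V)$.

Let $\mathbb T'$ be the image of $\mathbb T$ in $\operatorname{End}\mathcal H(V)$; we may assume it nonzero. The ideal of $\mathfrak Y$ is generated by its global sections. So the map $\hat{\mathcal O}_{\mathfrak X,\rho_x}\to\mathbb T'$ factors through $\hat{\mathcal O}_{\mathfrak Y,\rho_x}$.

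*Step 2: a closed condition.* Let $\tau$ be the embedding to which $\alpha$ belongs. In weight $\mu$, the eigenvalues of $\Theta$ on $D^+_{{\rm dif},\tau}/t^{k+1}$ are
$$e_i(\mu_\tau)+1-i+j\qquad(1\le i\le n,\ 0\le j\le k).$$
Let $r$ be the number of distinct affine functions that they define on $H_\alpha$. The number is the same on $H_{\alpha_0}$, by Weyl symmetry. For a de Rham representation $\Theta$ is semisimple. So the classical points used to define $\mathfrak Y$ satisfy
$$1\wedge\Theta\wedge\dots\wedge\Theta^r=0\quad\text{in }{\textstyle\bigwedge^{r+1}}\operatorname{End}\big(D^+_{{\rm dif},\tau}/t^{k+1}\big). \tag{6}$$
In a family of representations, $D^+_{\rm dif}/t^{k+1}$ is locally free and commutes with base change [KPX]. Thus (6) is a closed analytic condition.

The space $\mathfrak X$ need not carry a family of representations, so we use the universal Cayley–Hamilton algebra $\mathcal E$. It is coherent [WE], and it is an Azumaya algebra of rank $n^2$ on the absolutely irreducible locus, which is Zariski-open [Ch2].

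The space of quotient left modules of $\mathcal E$ that are locally free of rank $n^2$ is projective over $\mathfrak X$. It carries a family of representations, whose fiber above an irreducible $\rho$ is $\rho^{\oplus n}$. The image in $\mathfrak X$ of its locus (6) is closed. The union of this image with the reducible locus contains our classical points, hence contains $\mathfrak Y$.

So (6) holds at every point of $\mathfrak Y$ near $\rho_x$. Since $\mathfrak Y$ is reduced, it holds identically there. By Step 1 and (5), it then holds over $\mathbb T'$ for the operator
$$\Theta=\bigoplus_h(\psi-h)\quad\text{on}\quad\bigoplus_h\mathrm{Fil}^h\mathbf D_\tau/\mathrm{Fil}^{h+k+1}\mathbf D_\tau .$$

*Step 3: conclusion.* Let $\Lambda$ be a local factor of $\mathbb T'_{\mathfrak p}$. It is an Artinian algebra over the fraction field of $S/\alpha$. The operator $\Theta$ is triangular, with exactly $r$ distinct diagonal entries, all in that field.

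Hence $1,\dots,\Theta^{r-1}$ are independent modulo the maximal ideal. By (6), $\Lambda[\Theta]$ is free of rank $r$. It contains the $r$ spectral projectors, so it is spanned by them, and $\Theta$ is semisimple.

Put $\beta=-w\alpha$. This is the only positive root vanishing on $z$ in $\Lambda$. In a suitable basis adapted to $\mathcal G$ we therefore have $\psi=z+b'\mathsf E_\beta$. Here $\mathsf E_\beta$ is a root vector commuting with $z$, and $b'$ generates the ideal $(b)$.

In the standard representation, $\mathsf E_\beta$ joins two weights whose Hodge jumps differ by $|\beta(w_0(\lambda+\varrho))|=k$. So it acts nontrivially on some $\mathrm{Fil}^h/\mathrm{Fil}^{h+k+1}$. Semisimplicity forces $b'=0$. $\square$

## 4. Critical eigenclasses

### 4.1. The space $M$ as a module over $A$

**Proposition 4.1.** *The module $M$ has finite projective dimension over $A$, and $M'_{w_0}=\omega_{w_0}M_{w_0}$.*

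*Proof.* We check the hypotheses of Theorem 2.3. Condition (a) follows from (3). Let $\mathfrak p$ be a height one prime of $S$. If $\mathfrak p$ is not generated by a root in $\mathrm{Inv}(w)$, then $\omega_w$ is the unit ideal at $\mathfrak p$, and (b) and (c) are clear.

Let $\mathfrak p=(\alpha)$ with $\alpha\in\mathrm{Inv}(w)$, and localize everything at $\mathfrak p$. By (X3), $\omega_w=(c)$ and $(\alpha)=(b)(c)$. Proposition 3.3 says that $(b)M'_w\subset\alpha M_w$. Hence
$$\alpha M'_w=(c)(b)M'_w\subset\alpha\,\omega_wM_w .$$
Canceling $\alpha$ gives (b).

For (c), put $w'=ws_\alpha$, and pass to the factor of $E_{\mathfrak p}$ belonging to $\{w,w'\}$. The corresponding summand of $P_{\prec w}$ is $\Delta_{w'}$, and it maps onto $\nabla_w/\iota\Delta_w$.

Over the residue field of $\mathfrak p$, the only integral roots are $\pm\alpha$. By Verma's criterion, $\Delta_{w'}/\alpha$ is simple and $\Delta_w/\alpha$ is not. So $\nabla_w/\iota\Delta_w\ne0$. By Nakayama's lemma, the kernel of $\Delta_{w'}\to\nabla_w/\iota\Delta_w$ lies in $\alpha\Delta_{w'}$. Applying $\mathcal H$ gives (c), since $\alpha$ kills $\partial_w$.

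Thus $M$ has finite projective dimension. By (C1) and Lemma 2.1, the module $M/\omega_{w_0}M=M\otimes_AA_{\prec w_0}$ is free over $S$. It therefore equals $M_{\prec w_0}$, which is the last assertion. $\square$

### 4.2. Proof of Theorem 1

Put $N=M_{w_0}$, $N'=M'_{w_0}$ and $H_{\rm cl}=H(V_\lambda)[x]$. By §3.1 and Proposition 3.1:

- $\bar N'=H(\mathcal D_\lambda)_{(x)}$;
- $\bar N'$ injects into $\bar M$, because $M/N'$ is free over $S$;
- the map $\bar N'\to\bar N$ is the surjection $\mathrm{sp}:\bar N'\to H_{\rm cl}$ followed by an injection.

Since $\delta\in\omega_{w_0}$, multiplication by $\delta$ on $M$ factors through a map $N\to N'$. Multiplication by $\delta^2$ on $\bar M$ is therefore the composite of
$$f:\ \bar M\twoheadrightarrow\bar N\xrightarrow{\ \delta\ }\bar N'\xrightarrow{\ \mathrm{sp}\ }H_{\rm cl}\qquad\text{and}\qquad g:\ H_{\rm cl}\hookrightarrow\bar N\xrightarrow{\ \delta\ }\bar N'\hookrightarrow\bar M .$$

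By Proposition 4.1 and Lemma 2.5, the image of $H_{\rm cl}$ in $\bar N$ is $\omega_{w_0}\bar N=\delta\bar N$. So $f$ is surjective. The maximal ideal of $\mathbb T$ kills $H_{\rm cl}$, so $f$ factors through $M/(\psi)M$. By Lemma 2.4, $gf$ induces an isomorphism $M/(\psi)M\simeq\bar M[\psi]$. Hence $g$ is an isomorphism from $H_{\rm cl}$ onto $\bar M[\psi]$.

The image of $g$ consists of $x$-eigenvectors in $\bar N'$. Conversely, every $x$-eigenvector is killed by $(\psi)$. Thus the image of $g$ is exactly $H(\mathcal D_\lambda)[x]$. Moreover $g\circ\mathrm{sp}$ is multiplication by $\delta$ on $\bar N'$, where $\mathbb T$ acts through the image of $\mathbf H$. This proves the first part of the theorem. Another choice of bases or of local equation multiplies $\delta$ by a unit of $\mathbb T$, hence multiplies $g$ by a nonzero scalar.

If $x$ is not critical, $\delta$ is a unit. Then $\mathrm{sp}$ is bijective on $\bar N'$, and conditions 2 and 3 fail. If $x$ is critical, $\delta$ lies in the maximal ideal. Then $\mathrm{sp}(\delta\Phi)=\delta\,\mathrm{sp}(\Phi)=0$, which is condition 3. It follows that $\dim\bar N'\ge2m$, which gives condition 2. $\square$

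### 4.3. Proof of Theorem 3

Put $\mathcal N^\vee=\operatorname{Hom}_{\mathcal O(\Omega)}(\mathcal N,\mathcal O(\Omega))$, a finite $\mathcal O(\mathcal V)$-module. Since $\mathcal N$ commutes with specialization, the fiber of $\mathcal N^\vee$ at any point of $\mathcal V$ is dual to the eigenspace of that point.

By hypothesis and upper semicontinuity, all these fibers have dimension at least $m$. By Theorem 1, the fiber at $x$ has dimension $m$. After shrinking $\Omega$ there is therefore a surjection $\mathcal O(\mathcal V)^m\to\mathcal N^\vee$, bijective on every fiber. It is an isomorphism because $\mathcal V$ is reduced. In particular $\mathcal O(\mathcal V)$ is projective over $\mathcal O(\Omega)$.

Take for $\Phi_1,\dots,\Phi_m$ a basis of
$$\operatorname{Hom}_{\mathcal O(\mathcal V)}(\mathcal N^\vee,\mathcal O(\mathcal V))\ \subset\ \operatorname{Hom}_{\mathcal O(\Omega)}(\mathcal N^\vee,\mathcal O(\mathcal V))=\mathcal N\otimes_{\mathcal O(\Omega)}\mathcal O(\mathcal V).$$
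These classes specialize to a basis of every eigenspace. By reducedness, any class that specializes into the eigenspace at every point lies in this submodule. This gives uniqueness. $\square$

### 4.4. Proof of Proposition 2

Take $\lambda=0$, and let $x$ be the system of the constant function. Then $\varphi_{v,i}=q_v^{n-i}$, so $x$ is regular, and $\rho_x$ is a sum of characters. By strong approximation, an automorphic representation with these eigenvalues is a character. By Chebotarev's theorem, that character is trivial. So $m=1$ at every tame level.

Choose a split place $u\nmid p$ and include it in $\Sigma$. Let $K^p$ be hyperspecial at $u$, and let $K_1^p\subset K^p$ be obtained by taking an Iwahori subgroup at $u$. For a definite group, the construction of $\mathcal N$ and $\mathcal V$ does not use irreducibility.

At level $K^p$, there is a classical point of small slope above each sufficiently regular dominant weight in $\Omega$. Its automorphic representation is not a character. By strong approximation, its component at $u$ is infinite-dimensional. That component is unramified, so it has at least two independent Iwahori-fixed vectors.

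At level $K_1^p$, consider the closed locus in $\mathcal V$ where the fiber of $\mathcal N^\vee$ has dimension at least two. Its image in $\Omega$ is closed and contains a Zariski-dense set, so it is all of $\Omega$. The locus therefore contains $x$, the only point above $0$. Hence $\dim H(\mathcal D_0)[x]\ge2$ at this level. $\square$
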